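# Plane Poiseuille flow of an Oldroyd-B fluid is unstable at every Reynolds number, including zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that pressure-driven channel flow of a sufficiently dilute Oldroyd-B fluid is linearly unstable at every Reynolds number once the Weissenberg number $W$ is large. Without inertia the flow is also nonlinearly unstable. An inertialess instability was found numerically by Khalid et al. [Phys. Rev. Lett. **127**, 134502 (2021)] in a bounded window of $(1-\beta)W$, where $\beta$ is the solvent viscosity ratio. The modes constructed here belong to a different regime, in which $(1-\beta)W$ tends to infinity. They occur at every wavelength, and their eigenvalue and stability threshold are explicit to leading order. The proof corrects explicit approximate solutions by a contraction in a weighted space and uses no computer assistance.

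**Keywords:** Viscoelastic channel flow · Purely elastic instability · Centre mode · Contraction mapping

**Mathematics Subject Classification (2020):** 76A10 · 76E05 · 34E15

## 1. Introduction

Deciding whether elasticity alone can destabilize the flow in a straight channel is a classical problem in non-Newtonian fluid mechanics. After the computations of Ho and Denn [8] and of Wilson, Renardy and Renardy [17], inertialess Poiseuille flow of an Oldroyd-B fluid was long believed to be linearly stable. This agreed with Renardy's stability proof for inertialess Couette flow of a Maxwell fluid [14].

The picture changed when an unstable *centre mode* was computed at positive Reynolds number, first in a pipe [5] and then in a channel [10]. Khalid, Shankar and Subramanian [11] followed the channel mode down to zero Reynolds number, for $\beta>0.99$ and $W$ above about $974$. This mode underlies later computations of elastic travelling waves [3, 13], and it has also been computed for shear-thinning fluids [16]. The evidence consists of floating point spectra and formal expansions. To our knowledge, no proof of instability of the inertialess flow has been given for any parameter values.

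This paper gives such a proof. In the channel $|y|<1$, the velocity $\mathbf u$, pressure $p$ and symmetric conformation tensor $\mathbf A$ satisfy

$$
\begin{aligned}
&\mathrm{Re}\,(\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u)=-\nabla p+\beta\Delta\mathbf u+\tfrac{1-\beta}{W}\nabla\cdot\mathbf A,\qquad \nabla\cdot\mathbf u=0,\\
&\partial_t\mathbf A+\mathbf u\cdot\nabla\mathbf A-(\nabla\mathbf u)\mathbf A-\mathbf A(\nabla\mathbf u)^T=-\tfrac1W(\mathbf A-\mathbf I),
\end{aligned}\tag{1}
$$

with $\mathbf u=0$ at $y=\pm1$. Here $(\nabla\mathbf u)_{ij}=\partial_ju_i$, $\mathrm{Re}\ge0$, $W>0$ and $0<\beta<1$. Plane Poiseuille flow is the solution

$$
\bar{\mathbf u}=(U,0),\quad U=1-y^2,\quad \bar p=-2x,\quad
\bar{\mathbf A}=\begin{pmatrix}1+2W^2U'^2&WU'\\WU'&1\end{pmatrix}.\tag{2}
$$

We write $\Re$ and $\Im$ for real and imaginary parts. A number $\lambda$ is an *eigenvalue* at wavenumber $k>0$ if the linearization of (1) at (2) has a nonzero smooth solution proportional to $e^{ik(x-t)+\lambda t/W}$. It is *unstable* if $\Re\lambda>0$, and *varicose* if the stream function is odd in $y$. The results of this section are proved in Section 5.

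**Theorem 1 (Instability at every Reynolds number).** *There is $\beta_0<1$ with the following property. If*
$$\beta_0<\beta<1,\qquad \mathrm{Re}\ge0,\qquad W\ge\frac{1+\mathrm{Re}}{(1-\beta)^2},$$
*then at some wavenumber $k>0$ the flow (2) has an eigenvalue with $\Re\lambda\ge1/100$.*

This follows from a more precise statement. Define

$$
\delta=\frac{1-\beta}{\beta},\qquad
\tau=\frac{k\coth^2k}{16\pi^2\delta^2W},\qquad
D_\tau=\{\lambda:|\lambda-i\tau|\le\tfrac15\}.\tag{3}
$$

We show in Section 4 that for $\tau\ge1/2$ the equation

$$
\lambda+\frac1{8(1+\lambda)^2}+\frac1{64(1+\lambda)^3}=i\tau\tag{4}
$$

has exactly one root $\lambda_0(\tau)$ in $D_\tau$. Set

$$
\nu_*=\frac{\sqrt{3\sqrt{33}-3}}{4},\qquad
\tau_*=\nu_*\Big(1-\frac{19+15\nu_*^2}{64(1+\nu_*^2)^3}\Big)=0.872\ldots\tag{5}
$$

**Theorem 2 (Location of the eigenvalue).** *For every $K\ge2$ there are $\delta_0,C>0$ with the following property. If $0<\delta\le\delta_0$ and*
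$$0<k\le K,\qquad 0\le k\,\mathrm{Re}\le K,\qquad \tfrac12\le\tau\le K,\tag{6}$$
*then $D_\tau$ contains exactly one varicose eigenvalue $\lambda$, and*
$$|\lambda-\lambda_0(\tau)|\le C\sqrt\delta .$$
*Moreover, $\Re\lambda_0(\tau)$ has the sign of $\tau-\tau_*$.*

The idea of the proof is the following. Write the stream function as $y\phi(y)$. Outside a thin layer at the centreline, the dominant part of the fourth order equation for $\phi$ factors into two second order operators. One of them is the radial Helmholtz operator of $\mathbb R^5$. This provides explicit approximate solutions and an explicit approximate inverse. In a suitable weighted norm, the remaining terms define a contraction, uniformly in $\lambda$. The centre layer then enters the boundary conditions through one elementary integral, which gives (4).

The closest earlier work is the matched asymptotic analysis of Kerswell and Page [9]. The operator that we factor is their outer operator [9, (4.6)], taken at wave speed one. There are three differences.

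- They keep $\Lambda=(1-\beta)W$ fixed as $W\to\infty$ and solve the limiting problem numerically. They find instability in a bounded window, for instance $3.39<k\Lambda<9.82$ at $k=0.1$. In Theorem 2, $k\Lambda$ is of order $1/\delta$. The flow is therefore unstable far above that window.
- Polymer relaxation acts across the whole centre layer here. It produces the two small terms of (4), which decide the sign of the growth rate.
- All remainders are estimated.

Related asymptotic results for Kolmogorov flow appear in [1, 12]. We do not compute $\beta_0$, and we do not validate the numerical window of [9, 11].

Here are two consequences. The first gives an explicit neutral curve.

**Corollary 1 (Instability at every wavelength).** *Fix $k>0$ and $\mathrm{Re}\ge0$, and put*
$$\beta=1-\frac{\sigma}{\sqrt W},\qquad \sigma_*(k)=\frac{\sqrt k\,\coth k}{4\pi\sqrt{\tau_*}}.$$
*If $0<\sigma<\sigma_*(k)$, there is an unstable eigenvalue at wavenumber $k$ for all large $W$. There are also values $\sigma(W)\to\sigma_*(k)$ for which this wavenumber has a purely imaginary eigenvalue.*

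**Corollary 2 (Nonlinear instability without inertia).** *Let $\mathrm{Re}=0$, and let $(\beta,W,k)$ have an unstable eigenvalue, as in Theorem 1 or Corollary 1. Consider solutions of (1) for which $\mathbf u$, $\mathbf A$ and $p-\bar p$ are $2\pi/k$-periodic in $x$. There is $\eta_0>0$ such that, for every $m\ge2$, there are smooth positive definite data arbitrarily close to $\bar{\mathbf A}$ in $H^m$ whose solutions reach $\|\mathbf u-\bar{\mathbf u}\|_{L^2}\ge\eta_0$.*

The paper is organized as follows. Section 2 describes the method, and Section 3 applies it to the linearization of (1). Section 4 studies equation (4) and determines the unstable range of $\tau$. Section 5 proves the results above.

## 2. Description of the general method

We correct two approximate solutions of a linear differential equation and then locate a zero of their boundary determinant. The correction rests on a residual bound $Y$ and a contraction bound $Z$, in a weighted supremum norm and uniformly in a parameter. This arrangement is standard in validated continuation [2, 4]. Here both bounds are proved analytically.

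### 2.1 Newton-like operator and uniform contraction

Let $X$ be a Banach space of functions and $D\subset\mathbb C$ a closed disc. Consider a linear equation $\mathcal A\phi=F_\lambda\phi$, where $\mathcal A$ has a linear right inverse $Q$ defined on $X$. Let $\mathcal A\bar\phi=0$. Assume that $F_\lambda\bar\phi\in X$ and the bounded operator $F_\lambda Q:X\to X$ are holomorphic in $\lambda$ near $D$. Define
$$\mathcal T_\lambda f=F_\lambda(\bar\phi+Qf).$$

**Lemma 1.** *Suppose that for every $\lambda\in D$ there is $\bar f_\lambda\in X$ with*
$$\|\mathcal T_\lambda\bar f_\lambda-\bar f_\lambda\|\le Y,\qquad \|F_\lambda Q\|\le Z\le\tfrac12 .$$
*Then $\mathcal T_\lambda$ has a unique fixed point $f_\lambda$. It is holomorphic near $D$ and satisfies $\|f_\lambda-\bar f_\lambda\|\le2Y$. The function $\phi=\bar\phi+Qf_\lambda$ solves $\mathcal A\phi=F_\lambda\phi$.*

*Proof.* The fixed point is $f_\lambda=(I-F_\lambda Q)^{-1}F_\lambda\bar\phi$, where the inverse is given by the Neumann series. We have $\|f_\lambda-\bar f_\lambda\|\le Y+Z\|f_\lambda-\bar f_\lambda\|$ and $\mathcal A\phi=f_\lambda=F_\lambda\phi$. ∎

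### 2.2 Locating an eigenvalue

**Lemma 2.** *Let $E$ and $E_0$ be holomorphic near $D$, and let $E_0(\lambda_0)=0$ with $\lambda_0\in D$. Suppose that on $D$*
$$|E_0(\lambda)|\ge\alpha|\lambda-\lambda_0|,\qquad |E-E_0|\le\eta<\alpha\operatorname{dist}(\lambda_0,\partial D).$$
*Then $E$ has exactly one zero in $D$, and this zero lies within $\eta/\alpha$ of $\lambda_0$.*

*Proof.* The first inequality shows that $\lambda_0$ is the only zero of $E_0$ and that it is simple. Rouché's theorem gives the count. At the zero of $E$ we have $\alpha|\lambda-\lambda_0|\le|E_0|\le\eta$. ∎

## 3. Application to the Oldroyd-B system

Throughout this section we assume (6) and $\lambda\in D_\tau$. All constants, including those in $O(\cdot)$ and $\asymp$, depend only on $K$. Set

$$
\varepsilon=(kW)^{-1/2},\quad h=\frac1{ikW}=-i\varepsilon^2,\quad \Gamma=1+\lambda,\quad s=h\Gamma-y^2,\quad \rho=(\varepsilon^2+y^2)^{1/2}.
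$$

By (3),

$$
\delta=\frac{k\coth k}{4\pi\sqrt\tau}\,\varepsilon\asymp\varepsilon .\tag{7}
$$

We take $\delta$ small, so that $\varepsilon\le1/4$ and $\beta\ge1/2$. Since $|\Im s|=\varepsilon^2\Re\Gamma\ge\frac45\varepsilon^2$ and $y^2\le|s|+C\varepsilon^2$, we have

$$|s|\asymp\rho^2\qquad(y\in\mathbb R).\tag{8}$$

### 3.1 The eigenvalue problem

Omitting the exponential factor, let $(\psi',-ik\psi)$ be the velocity perturbation and $a_{ij}$ the perturbation of $\mathbf A$. On such modes, $\partial_t+U\partial_x+1/W$ acts as multiplication by $iks$. The linearized constitutive equation is

$$
\begin{aligned}
iks\,a_{22}&=2k^2WU'\psi-2ik\psi',\\
iks\,a_{12}&=ikWU''\psi+U'a_{22}+k^2(1+2W^2U'^2)\psi+\psi'',\\
iks\,a_{11}&=4ikW^2U'U''\psi+2U'a_{12}+2ik(1+2W^2U'^2)\psi'+2WU'\psi''.
\end{aligned}
$$

With $B=ha_{22}$, $T=a_{12}/W$ and $N=ika_{11}/W$, this becomes

$$
\begin{aligned}
sB&=4y\psi-2h\psi',\\
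sT&=-8h^{-1}y^2\psi-2\psi-2yB+h(\psi''+k^2\psi),\\
sN&=16h^{-1}y(y\psi)'-4yT-4y\psi''-2k^2h\psi'.
\end{aligned}\tag{9}
$$

Let $\Delta_k=\partial_y^2-k^2$. The curl of the linearized momentum equation is

$$
\Delta_k^2\psi+\delta\,(N'+T''+k^2T+k^2B')=\frac{ik\,\mathrm{Re}}{\beta}\big[(h\lambda-y^2)\Delta_k\psi+2\psi\big].\tag{10}
$$

Conversely, given a solution of (9)–(10), the first momentum equation defines the pressure, because $k\ne0$. The second momentum equation then follows from (10). Hence $\lambda$ is a varicose eigenvalue exactly when (9)–(10) has a nonzero odd solution with $\psi(1)=\psi'(1)=0$.

After substitution of (9), equation (10) has order four and analytic coefficients. Its leading coefficient is $1+\delta h/s$, which does not vanish since $\Re(s/h)=\Re\Gamma>0$. The equation is invariant under $y\mapsto-y$. Its odd solutions are those with $\psi(0)=\psi''(0)=0$, and they form a space of dimension two.

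### 3.2 Factorization of the dominant part

Put $\psi=y\phi$ and
$$T=8h^{-1}y\phi+T_1,\qquad N=-16h^{-1}y\phi'+N_1 .$$
Since $s=h\Gamma-y^2$, all terms containing $h^{-1}$ cancel from (9). What remains is

$$
\begin{aligned}
sB&=4y\psi-2h\psi',\\
sT_1&=-(8\Gamma+2)\psi-2yB+h(\psi''+k^2\psi),\\
sN_1&=16\Gamma y\phi'-4y(T_1+\psi'')-2k^2h\psi'.
\end{aligned}\tag{11}
$$

With $\omega=\Delta_k\phi$, we have the identities
$$\Delta_k^2(y\phi)=y\Delta_k\omega+4\omega',\qquad -16(y\phi')'+8(y\phi)''+8k^2y\phi=-8y\omega .$$
Dividing (10) by $y$ therefore gives, on $(0,1]$,

$$
\mathcal A\phi=F_\lambda\phi,\qquad \mathcal A=\mathcal H\Delta_k,\qquad \mathcal H=\partial_y^2+\frac4y\partial_y-L^2,\tag{12}
$$

where $L^2=k^2+8i\delta/\varepsilon^2$ and

$$
F_\lambda\phi=-\frac\delta y\big(N_1'+T_1''+k^2T_1+k^2B'\big)
+\frac{ik\,\mathrm{Re}}\beta\Big[(h\lambda-y^2)\Big(\Delta_k\phi+\frac{2\phi'}y\Big)+2\phi\Big].\tag{13}
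$$

No term has been neglected. We choose the root $L$ with $0<\arg L<\pi/4$. By (7), $\Re L\asymp|L|\asymp\varepsilon^{-1/2}$.

### 3.3 Analytic estimates

Define the weight
$$w(y)=\frac{\varepsilon}{\rho^4}+\frac1\varepsilon .$$
Weighted geometric means of its two terms give

$$1\le\varepsilon w,\qquad \rho^{-2}\le w,\qquad \rho^{-3}\le\varepsilon^{-1/2}w.\tag{14}$$

Let $X$ be the space of bounded continuous functions on $(0,1]$, with norm $\|f\|=\sup|f|/w$. For $\chi\in C^4(0,1]$, set
$$[\chi]=\sup_{0<y\le1}\Big(\frac{|\chi|}\rho+\frac{\rho|\chi'|}y+\rho|\chi''|+\frac{|\chi'''|}{yw}+\frac{|\chi''''|}w\Big).$$

The operator $\mathcal H$ is $\Delta-L^2$ acting on radial functions in $\mathbb R^5$. Its fundamental solution gives the right inverse
$$(\mathcal Gf)(|\xi|)=-\frac1{8\pi^2}\int_{|\xi'|<1}\frac{(1+L|\xi-\xi'|)\,e^{-L|\xi-\xi'|}}{|\xi-\xi'|^3}\,f(|\xi'|)\,d\xi',\qquad \xi\in\mathbb R^5 .$$
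A right inverse of $\Delta_k$ is
$$(V\omega)(y)=\int_0^y\frac{\sinh k(y-r)}k\,\omega(r)\,dr .$$
Thus $Q=V\mathcal G$ is a right inverse of $\mathcal A$, and it does not depend on $\lambda$.

**Lemma 3.** *For $f\in X$ we have $[Qf]\le C\|f\|$. If $|f|\le\varepsilon\rho^{-4}$, then $|\mathcal Gf|\le C\varepsilon\rho^{-2}$.*

*Proof.* The kernel of $\mathcal G$ is bounded by $C|\xi-\xi'|^{-3}$, and its $L^1$ norm is at most $C|L|^{-2}\le C\varepsilon$. For a radial density $f$, Newton's formula reads

$$\frac1{8\pi^2}\int_{\mathbb R^5}\frac{f(|\xi'|)}{|\xi-\xi'|^3}\,d\xi'=\frac13\int_0^\infty\frac{r^4f(r)}{\max(y,r)^3}\,dr,\qquad y=|\xi|.\tag{15}$$

For $f=\rho^{-4}$, the right side is at most $C\min(y^{-2},\varepsilon^{-2})$. This proves the second assertion.

Now let $\|f\|\le1$ and $\omega=\mathcal Gf$. Applying the two kernel bounds to the two terms of $w$ gives
$$|\omega|\le C(\varepsilon\rho^{-2}+1).$$
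By (14), $|f+L^2\omega|\le Cw$. The function $\omega$ is $C^1$ on $\mathbb R^5$ and satisfies $(y^4\omega')'=y^4(f+L^2\omega)$. Since $y^4w(y)$ is increasing, integration gives $|\omega'|\le Cyw$. The equation then gives $|\omega''|\le Cw$.

For $\chi=V\omega$ we get
$$|\chi'|\le C\big(\arctan(y/\varepsilon)+y\big)\le Cy/\rho,\qquad |\chi|\le C\rho .$$
The remaining bounds follow from $\chi''=\omega+k^2\chi$ and its first two derivatives. ∎

### 3.4 Computation of $Z$

**Lemma 4.** *For $\phi\in C^4(0,1]$,*

$$
|F_\lambda\phi|\le C\varepsilon\Big(\frac{|\phi|}{\rho^4}+\frac{|\phi'|}{y\rho^2}+\frac{|\phi''|}{\rho^2}+\frac{|\phi'''|}y+|\phi''''|\Big)+C\Big(|\phi|+\frac{\rho^2|\phi'|}y+\rho^2|\phi''|\Big).\tag{16}
$$

*Consequently $\|F_\lambda\chi\|\le C\sqrt\varepsilon\,[\chi]$, and one can take $Z=C\sqrt\varepsilon$.*

*Proof.* By (11) and $s'=-2y$, the expression $N_1'+T_1''+k^2T_1+k^2B'$ is a finite sum of terms
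$$k^{2l}\,y^ah^bs^{-c}\,\phi^{(j)},\qquad a,b,c,l\ge0,\quad 0\le j\le4,$$
whose coefficients are fixed polynomials in $\Gamma$. Give such a term the degree $a+2b-2c-j-2l$. Differentiation lowers the degree by one. By (11), the functions $\psi$, $B$, $T_1$ and $N_1$ are homogeneous of degrees $1$, $0$, $-1$ and $-2$. So every term of the sum has degree $-3$, that is,

$$a+2b-2c=j-3+2l.\tag{17}$$

By (8), the coefficient of $\phi^{(j)}$ in such a term is $O(\rho^{j-3+2l})$. If $j$ is even, then $a$ is odd by (17), and the coefficient is $O(y\rho^{j-4+2l})$. Multiplying by $\delta/y$ gives the first part of (16). The second part bounds the inertial term of (13), since $|h\lambda-y^2|\le C\rho^2$.

From (16) and (14),
$$|F_\lambda\chi|\le C(\varepsilon\rho^{-3}+\varepsilon w+1)[\chi]\le C\sqrt\varepsilon\,w\,[\chi].$$
Lemma 3 now gives the bound on $F_\lambda Q$. ∎

The same expansion shows that $F_\lambda$ is a combination of $\phi$, $\phi'/y$, $\phi''$, $\phi'''/y$ and $\phi''''$. Its coefficients are continuous on $[0,1]$ and holomorphic for $\Re\lambda>-1$. This gives the holomorphy required in Lemma 1.

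### 3.5 Computation of $Y$

We apply Lemma 1 to two approximate solutions.

#### 3.5.1 The centre solution

Let $T_\circ$ and $N_\circ$ be the functions $T_1$ and $N_1$ obtained from (11) by taking $\phi=1$ and dropping the terms with a factor $k^2$:

$$
T_\circ=-\frac{(8\Gamma+2)y}s-\frac{8y^3-4hy}{s^2},\qquad
N_\circ=\frac{(32\Gamma+8)y^2}{s^2}+\frac{32y^4-16hy^2}{s^3}.\tag{18}
$$

Set
$$M=N_\circ+T_\circ',\qquad \bar\phi_1=\cosh ky,\qquad \bar f_1=-\delta M'/y .$$
Then $\mathcal A\bar\phi_1=0$. The degree count gives $|M|\le C\rho^{-2}$ and $|\bar f_1|\le C\varepsilon\rho^{-4}$ on all of $(0,\infty)$. In particular $\|\bar f_1\|\le C$.

The difference $F_\lambda1-\bar f_1$ consists of the inertial term and the terms with $l\ge1$. It is therefore $O(1+\varepsilon\rho^{-2})=O(\varepsilon w)$. Also $[\cosh ky-1]\le C$. The residual is
$$F_\lambda(\cosh ky-1)+(F_\lambda1-\bar f_1)+F_\lambda Q\bar f_1,$$
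so Lemma 4 allows $Y=C\sqrt\varepsilon$.

#### 3.5.2 The wall solution

The even entire function
$$\mathcal J(z)=\frac{z\cosh z-\sinh z}{z^3}=\frac14\int_{-1}^1(1-r^2)\cosh(zr)\,dr$$
satisfies $\mathcal J''+4\mathcal J'/z=\mathcal J$. Set
$$\omega_2(y)=2L^3e^{-L}\mathcal J(Ly),\qquad \bar\phi_2=V\omega_2,\qquad \bar f_2=0 .$$
Then $\mathcal A\bar\phi_2=\mathcal H\omega_2=0$.

On $(0,\frac12]$, the integral formula shows that $\omega_2$, $\omega_2'/y$ and $\omega_2''$ are $O(|L|^5e^{-\Re L/2})$. This is smaller than any power of $\varepsilon$, and by (16) the same is true of $F_\lambda\bar\phi_2$ on that interval.

On $[\frac12,1]$, the closed formula gives
$$\omega_2=Ly^{-2}e^{-L(1-y)}\big(1+O(|L|^{-1})\big),\qquad |\omega_2^{(j)}|\le C|L|^{1+j}\quad(j\le2).$$
Hence $\bar\phi_2^{(j)}=O(|L|^{j-1})$ there for $0\le j\le4$. By (16),
$$|F_\lambda\bar\phi_2|\le C(\varepsilon|L|^3+|L|)\le C\varepsilon^{-1/2}\le C\sqrt\varepsilon\,w .$$
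Again we can take $Y=C\sqrt\varepsilon$. Integrating $\omega_2$ against $k^{-1}\sinh k(1-y)$ and against $\cosh k(1-y)$ also gives

$$\bar\phi_2(1)=O(\sqrt\varepsilon),\qquad \bar\phi_2'(1)=1+O(\sqrt\varepsilon).\tag{19}$$

### 3.6 Explicit computation of the dispersion function

Using principal square roots, define
$$\Phi(\lambda)=\sqrt\Gamma\Big(1-\frac1{2\Gamma}-\frac1{8\Gamma^2}\Big),\qquad E_0(\lambda)=1-\frac{\Phi(\lambda)}{\sqrt{i\tau}} .$$

**Lemma 5.** *We have $(\bar\phi_1+Q\bar f_1)(1)=E_0(\lambda)\cosh k+O(\sqrt\varepsilon)$.*

*Proof.* We compare $\omega=\mathcal G\bar f_1$ with the Newtonian potential of $\bar f_1$ on all of $\mathbb R^5$, which by (15) is
$$\omega_0(y)=-\frac13\int_0^\infty\frac{r^4\bar f_1(r)}{\max(y,r)^3}\,dr .$$
Both functions are $O(\varepsilon\rho^{-2})$, by Lemma 3 and its proof. So their $L^1$ norms in $y$ are bounded, and the range $y\ge\sqrt\varepsilon$ contributes $O(\sqrt\varepsilon)$.

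For $|\arg z|\le\pi/4$ we have $|(1+z)e^{-z}-1|\le C\min(1,|z|^2)\le C|z|^{3/2}$. Thus, for $y=|\xi|\le\sqrt\varepsilon$,
$$|\omega-\omega_0|\le C\varepsilon|L|^{3/2}\int_{\mathbb R^5}\frac{d\xi'}{|\xi-\xi'|^{3/2}|\xi'|^4}+C\varepsilon\le C\varepsilon^{1/4}y^{-1/2}.$$
The term $C\varepsilon$ accounts for the region $|\xi'|>1$, and the integral is evaluated by scaling. The last bound has integral $O(\sqrt\varepsilon)$ over $(0,\sqrt\varepsilon)$. On that interval, $k^{-1}\sinh k(1-y)=k^{-1}\sinh k+O(\sqrt\varepsilon)$. Therefore

$$(Q\bar f_1)(1)=\frac{\sinh k}k\int_0^\infty\omega_0\,dy+O(\sqrt\varepsilon).\tag{20}$$

Since $\int_0^\infty\max(y,r)^{-3}dy=\frac32r^{-2}$, Fubini's theorem and an integration by parts give
$$\int_0^\infty\omega_0\,dy=\frac\delta2\int_0^\infty rM'(r)\,dr=-\frac\delta2\int_0^\infty M\,dy=-\frac\delta2\int_0^\infty N_\circ\,dy .$$
Here we used that $yM$ and $T_\circ$ vanish at $0$ and at $\infty$.

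Write $s=-(y^2+g^2)$ with $g=\varepsilon e^{i\pi/4}\sqrt\Gamma$. Then $\Re g>0$ and $h/g^2=-1/\Gamma$, and
$$\int_0^\infty\frac{y^2}{s^2}\,dy=\frac\pi{4g},\qquad \int_0^\infty\frac{y^4}{s^3}\,dy=-\frac{3\pi}{16g},\qquad \int_0^\infty\frac{y^2}{s^3}\,dy=-\frac\pi{16g^3}.$$
By (18),
$$\int_0^\infty N_\circ\,dy=\frac\pi g\Big(8\Gamma-4-\frac1\Gamma\Big)=\frac{8\pi}\varepsilon e^{-i\pi/4}\Phi(\lambda).$$
By (7), this gives $\int_0^\infty\omega_0\,dy=-k\coth k\;\Phi(\lambda)/\sqrt{i\tau}$. Inserting this in (20) proves the lemma. ∎

**Proposition 1.** *For small $\delta$ there is a function $E$, holomorphic near $D_\tau$, whose zeros in $D_\tau$ are exactly the varicose eigenvalues. It satisfies $|E-E_0|\le C\sqrt\delta$ on $D_\tau$.*

*Proof.* For small $\delta$ we have $Z\le1/2$. Lemma 1 gives solutions $\phi_j=\bar\phi_j+Qf_j$ of (12), for $j=1,2$, with $\|f_j-\bar f_j\|\le C\sqrt\varepsilon$. By Lemmas 3 and 5 and by (19),
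$$
\begin{aligned}
\phi_1(1)&=E_0\cosh k+O(\sqrt\varepsilon),&\qquad \phi_1'(1)&=O(1),\\
\phi_2(1)&=O(\sqrt\varepsilon),&\qquad \phi_2'(1)&=1+O(\sqrt\varepsilon).
\end{aligned}
$$

The functions $\psi_j=y\phi_j$ solve the regular equation (10) on $(0,1]$, so they extend to analytic solutions on $[-1,1]$. We have $\psi_j(0)=0$ and $\psi_j''(0)=2\phi_j'(0)=0$, so both are odd. They are independent, because $\phi_1(0)=1$, $\phi_2(0)=0$ and $\phi_2'(1)\ne0$. Hence they span the odd solutions.

A nontrivial combination satisfies $\psi(1)=\psi'(1)=0$ exactly when
$$E(\lambda)=\frac{\phi_1(1)\phi_2'(1)-\phi_1'(1)\phi_2(1)}{\cosh k}$$
vanishes. The estimate follows from the four boundary values above and (7). ∎

## 4. Choice of the parameter $\tau$

Let
$$q(\lambda)=\frac1{8\Gamma^2}+\frac1{64\Gamma^3},\qquad \Gamma=1+\lambda .$$
Expanding the square gives

$$\Phi(\lambda)^2=\lambda+q(\lambda).\tag{21}$$

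Thus (4) is the equation $\Phi^2=i\tau$.

### 4.1 The root of the limiting equation

**Lemma 6.** *For $\tau\ge1/2$, equation (4) has a unique root $\lambda_0(\tau)$ in $D_\tau$. It is smooth in $\tau$ and lies at distance at least $1/50$ from $\partial D_\tau$. Moreover $E_0(\lambda_0)=0$. For $\tau\le K$ we have $|E_0(\lambda)|\ge\alpha|\lambda-\lambda_0|$ on $D_\tau$, with $\alpha=\alpha(K)>0$.*

*Proof.* On $D_\tau$ we have $|\Gamma|\ge\frac{\sqrt5}2-\frac15>0.9$. Hence $|q|<0.18$ and $|q'|<1/2$. The map $\lambda\mapsto i\tau-q(\lambda)$ is therefore a contraction of $D_\tau$, and its fixed point lies within $0.18$ of $i\tau$. Smoothness follows from the implicit function theorem. By (21),
$$|\Phi^2-i\tau|\ge\tfrac12|\lambda-\lambda_0|\quad\text{on }D_\tau .$$

On $D_\tau$ we also have $0<\arg\sqrt\Gamma<\pi/4$ and $\big|\frac1{2\Gamma}+\frac1{8\Gamma^2}\big|<1$. Thus $-\pi/2<\arg\Phi<3\pi/4$, and so $\Phi+\sqrt{i\tau}\ne0$. The last two claims follow from
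$$E_0=\frac{i\tau-\Phi^2}{\sqrt{i\tau}\,(\Phi+\sqrt{i\tau})},$$
whose denominator is bounded in terms of $K$. ∎

### 4.2 The unstable range

**Lemma 7.** *For $\tau\ge1/2$, $\Re\lambda_0(\tau)$ has the sign of $\tau-\tau_*$. Moreover $\Re\lambda_0(2)>0.015$.*

*Proof.* For real $\nu$,

$$q(i\nu)=\frac{9-3\nu^2-8\nu^4-i\nu(19+15\nu^2)}{64(1+\nu^2)^3}.\tag{22}$$

Suppose that $\lambda_0(\tau)=i\nu$. Then $\nu>0$, and the real part of (4) gives $8\nu^4+3\nu^2=9$. So $\nu=\nu_*$, and the imaginary part gives $\tau=\tau_*$. Conversely, $\nu_*=0.943\ldots$, so $i\nu_*$ lies in $D_{\tau_*}$ and $\lambda_0(\tau_*)=i\nu_*$. Thus $\tau_*$ is the only zero of $\Re\lambda_0$.

Differentiating (4) gives
$$\frac{d}{d\tau}\Re\lambda_0=\frac{\Im q'(\lambda_0)}{|1+q'(\lambda_0)|^2}.$$
At $\tau_*$, the angle $\vartheta=\arg\Gamma$ lies in $(0,\pi/4)$. Hence
$$\Im q'=\frac{\sin3\vartheta}{4|\Gamma|^3}+\frac{3\sin4\vartheta}{64|\Gamma|^4}>0 .$$
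This proves the first claim.

On $D_2$ we have $|\Gamma|>2$, so $|q|<0.034$ and $|q'|<0.035$. It follows that $|\lambda_0(2)-2i|<0.034$ and $|q(\lambda_0(2))-q(2i)|<0.0012$. By (22), $-\Re q(2i)=131/8000$. Therefore
$$\Re\lambda_0(2)=-\Re q(\lambda_0(2))>\tfrac{131}{8000}-0.0012>0.015 .\qquad∎$$

## 5. Proofs of the main results

### 5.1 Proof of Theorem 2

For small $\delta$, Proposition 1 and Lemma 6 verify the hypotheses of Lemma 2 on $D_\tau$, with $\eta=C\sqrt\delta$. This gives the existence, uniqueness and location of the eigenvalue. The sign of $\Re\lambda_0$ is given by Lemma 7. ∎

### 5.2 Proof of Theorem 1

Take $K=2$ in Theorem 2. Choose $\beta_0$ so that $\beta>\beta_0$ implies $\delta\le\delta_0$ and $C\sqrt\delta\le0.005$. The hypothesis on $W$ gives $\delta^2W\ge1+\mathrm{Re}$.

The function $k\coth^2k$ tends to infinity as $k\to0$ and is less than $2$ at $k=1$. So there is $k\in(0,1)$ with $k\coth^2k=32\pi^2\delta^2W$, that is, with $\tau=2$. For this $k$,
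$$k=\frac{(k\coth k)^2}{32\pi^2\delta^2W}\le\frac1{1+\mathrm{Re}},$$
so (6) holds. Theorem 2 and Lemma 7 give an eigenvalue with $\Re\lambda\ge0.015-0.005=1/100$. ∎

### 5.3 Proof of Corollary 1

As $W\to\infty$, we have $\delta\to0$ and $\tau\to\tau_*\sigma_*^2/\sigma^2$, locally uniformly in $\sigma>0$. If $\sigma<\sigma_*$, the limit exceeds $\tau_*$. Theorem 2, with $K$ large enough, then gives the first claim.

For $\sigma$ in a small fixed interval around $\sigma_*$ and for large $W$, Theorem 2 gives a unique varicose eigenvalue in $D_\tau$. Solutions of (10) depend continuously on the parameters, so this eigenvalue is a bounded function of $\sigma$ with closed graph. It is therefore continuous. For each small $\eta>0$ and all large $W$, its real part is positive at $\sigma_*-\eta$ and negative at $\sigma_*+\eta$. The intermediate value theorem gives the second claim. ∎

### 5.4 Proof of Corollary 2

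We use Grenier's construction of approximate solutions [6]. As in [15], it involves only finitely many Fourier modes. Constants may now depend on $\beta$, $W$ and $k$.

*The perturbation equation.* Let $a=\mathbf A-\bar{\mathbf A}$. Then $\mathbf v=\mathbf u-\bar{\mathbf u}=\mathcal Sa$ is the periodic no-slip Stokes flow with force $(\delta/W)\nabla\cdot a$. The operator $\mathcal S:H^m\to H^{m+1}$ is bounded for every $m\ge0$. System (1) becomes $\partial_ta=\mathcal La+\mathcal N(a,a)$, where

$$
\begin{aligned}
\mathcal La&=-U\partial_xa-\tfrac1Wa+(\nabla\bar{\mathbf u})a+a(\nabla\bar{\mathbf u})^T-\mathbf v\cdot\nabla\bar{\mathbf A}+(\nabla\mathbf v)\bar{\mathbf A}+\bar{\mathbf A}(\nabla\mathbf v)^T,\\
\mathcal N(a,b)&=-\mathcal Sa\cdot\nabla b+(\nabla\mathcal Sa)b+b(\nabla\mathcal Sa)^T.
\end{aligned}
$$

The transport velocity is divergence free and vanishes at the walls, and $H^2$ is an algebra. The usual Stokes–transport iteration (compare [7]) gives a unique local solution in $H^2$. It continues as long as its $H^2$ norm stays bounded.

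*The linear evolution.* On the Fourier mode $e^{inkx}$, $\mathcal L$ acts as a bounded operator $\mathcal L_n$ on $H^m(-1,1)^3$. Let $m\ge1$ and let $a\in H^m$ belong to this mode. Then $\mathbf v$, $\partial_x\mathbf v$ and $\partial_yv_2=-\partial_xv_1$ lie in $H^{m+1}$.

The combination $\partial_yv_1+(\delta/W)a_{12}$ also lies in $H^{m+1}$. For $n=0$ it is constant. For $n\ne0$ it equals $\psi''+(\delta/W)a_{12}$, and the claim follows from $\psi\in H^{m+2}$ and
$$\Delta_{nk}^2\psi=-\frac\delta W\big[ink(a_{11}-a_{22})'+a_{12}''+n^2k^2a_{12}\big].$$

Thus $\mathcal L_n=\mathcal M_n+\mathcal K_n$, where $\mathcal K_n:H^m\to H^{m+1}$ is bounded. The operator $\mathcal M_n$ is multiplication by a smooth triangular matrix, with diagonal entries
$$-inkU-\tfrac1W,\qquad -inkU-\tfrac{1+\delta}W,\qquad -inkU-\tfrac1W .$$
For $\Re z>0$, the operator $z-\mathcal M_n$ is invertible on every $H^m$. By the Fredholm alternative, the spectrum of $\mathcal L_n$ in $\Re z>0$ consists of eigenvalues. Their eigenfunctions are smooth, so this part of the spectrum does not depend on $m$.

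Let $\gamma_*$ be the supremum of the real parts of these eigenvalues over all $n$. It is positive by hypothesis. It is finite because $\Re\langle\mathcal La,a\rangle_{L^2}\le C\|a\|_{L^2}^2$. Since $\mathcal L_n$ is bounded, for each $\gamma'>\gamma_*$ we have

$$\|e^{t\mathcal L_n}\|_{H^m\to H^m}\le C_{n,m,\gamma'}\,e^{\gamma't}\qquad(t\ge0).\tag{23}$$

Choose an eigenvalue with real part $\gamma>\gamma_*/2$, and let $a_1(t)$ be the real part of the corresponding growing mode. Its velocity is not zero: otherwise the eigenvalue equation would be a triangular system with nonvanishing diagonal. Its index $n$ is not zero either. Indeed, for $n=0$ an eigenvalue $z$ with $\Re z>0$ gives $a_{22}=0$ and
$$(zW+1)a_{12}=-\delta\big(a_{12}-\text{mean of }a_{12}\big),$$
which forces $a=0$. It follows that $\|\mathcal Sa_1(t)\|_{L^2}=c_1e^{\gamma t}$ with $c_1>0$.

*The nonlinear evolution.* For $j\ge2$, define $a_j$ by
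$$\partial_ta_j=\mathcal La_j+\sum_{l=1}^{j-1}\mathcal N(a_l,a_{j-l}),\qquad a_j(0)=0 .$$
Each $a_j$ contains finitely many Fourier modes. Using (23) with $\gamma'<2\gamma$, induction gives $\|a_j(t)\|_{H^m}\le C_{j,m}e^{j\gamma t}$ for all $m$.

Put $\tilde a=\sum_{j=1}^J\eta^ja_j$ and $\theta=\eta e^{\gamma t}$. For $\theta\le1$, the function $\tilde a$ solves the perturbation equation up to a residual of $H^2$ norm at most $C_J\theta^{J+1}$. Let $a$ be the solution with $a(0)=\eta a_1(0)$, and put $b=a-\tilde a$. Up to that residual,
$$\partial_tb=\mathcal Lb+\mathcal N(\tilde a+b,b)+\mathcal N(b,\tilde a),\qquad b(0)=0 .$$
As long as $\|\tilde a\|_{H^3}\le1$ and $\|b\|_{H^2}\le1$, the $H^2$ transport estimate gives
$$\frac d{dt}\|b\|_{H^2}\le C_*\|b\|_{H^2}+C_J\theta^{J+1},$$
where $C_*$ does not depend on $J$.

Fix $J\ge1$ with $(J+1)\gamma>C_*$. Gronwall's inequality gives $\|b\|_{H^2}\le C\theta^{J+1}$. We also have $\|\tilde a\|_{H^3}\le C\theta$. Hence the solution exists and these bounds persist until $\theta$ reaches a small value $\theta_0$, independent of $\eta$. If $\theta_0$ is small enough, then at that time
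$$\|\mathbf u-\bar{\mathbf u}\|_{L^2}\ge c_1\theta_0-C\theta_0^2\ge\tfrac12c_1\theta_0=:\eta_0 .$$
The initial data $\bar{\mathbf A}+\eta a_1(0)$ are smooth and are positive definite for small $\eta$. They tend to $\bar{\mathbf A}$ in every $H^m$ as $\eta\to0$. ∎

## References

[1] G. Boffetta, A. Celani, A. Mazzino, A. Puliafito and M. Vergassola. The viscoelastic Kolmogorov flow: eddy viscosity and linear stability. *J. Fluid Mech.*, 523:161–170, 2005.

[2] M. Breden, J.-P. Lessard and M. Vanicat. Global bifurcation diagram of steady states of systems of PDEs via rigorous numerics: a 3-component reaction-diffusion system. arXiv:1511.01414.

[3] G. Buza, M. Beneitez, J. Page and R. R. Kerswell. Finite-amplitude elastic waves in viscoelastic channel flow from large to zero Reynolds number. *J. Fluid Mech.*, 951:A3, 2022.

[4] S. Day, J.-P. Lessard and K. Mischaikow. Validated continuation for equilibria of PDEs. *SIAM J. Numer. Anal.*, 45:1398–1424, 2007.

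[5] P. Garg, I. Chaudhary, M. Khalid, V. Shankar and G. Subramanian. Viscoelastic pipe flow is linearly unstable. *Phys. Rev. Lett.*, 121:024502, 2018.

[6] E. Grenier. On the nonlinear instability of Euler and Prandtl equations. *Comm. Pure Appl. Math.*, 53:1067–1091, 2000.

[7] C. Guillopé and J.-C. Saut. Existence results for the flow of viscoelastic fluids with a differential constitutive law. *Nonlinear Anal.*, 15:849–869, 1990.

[8] T. C. Ho and M. M. Denn. Stability of plane Poiseuille flow of a highly elastic liquid. *J. Non-Newtonian Fluid Mech.*, 3:179–195, 1977.

[9] R. R. Kerswell and J. Page. Asymptotics of the centre mode instability in viscoelastic channel flow: with and without inertia. arXiv:2312.09340.

[10] M. Khalid, I. Chaudhary, P. Garg, V. Shankar and G. Subramanian. The centre-mode instability of viscoelastic plane Poiseuille flow. *J. Fluid Mech.*, 915:A43, 2021.

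[11] M. Khalid, V. Shankar and G. Subramanian. Continuous pathway between the elasto-inertial and elastic turbulent states in viscoelastic channel flow. *Phys. Rev. Lett.*, 127:134502, 2021.

[12] T. Lewy and R. R. Kerswell. Revisiting 2D viscoelastic Kolmogorov flow: a centre-mode-driven transition. arXiv:2410.07402.

[13] A. Morozov. Coherent structures in plane channel flow of dilute polymer solutions with vanishing inertia. *Phys. Rev. Lett.*, 129:017801, 2022.

[14] M. Renardy. A rigorous stability proof for plane Couette flow of an upper convected Maxwell fluid at zero Reynolds number. *Eur. J. Mech. B Fluids*, 11:511–516, 1992.

[15] F. Rousset and N. Tzvetkov. Transverse nonlinear instability of solitary waves for some Hamiltonian PDE's. *J. Math. Pures Appl.*, 90:550–590, 2008.

[16] C. S. Skene, J. S. Oishi, K. J. Burns, M. Linkmann, G. M. Vasil and A. Morozov. Purely elastic centre-mode instability in channel and pipe flows of a simplified Phan-Thien-Tanner fluid. arXiv:2611.14104.

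[17] H. J. Wilson, M. Renardy and Y. Renardy. Structure of the spectrum in zero Reynolds number shear flow of the UCM and Oldroyd-B liquids. *J. Non-Newtonian Fluid Mech.*, 80:251–268, 1999.
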